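\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
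\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\PSL}{\mathbf{PSL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\let\ol\overline

\title[Abelian varieties without a rationality hypothesis]{Constructing abelian varieties from Galois representations without a rationality hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irreducible rank two $\ell$-adic sheaf on a curve over a number field, with cyclotomic determinant and infinite monodromy at some puncture, is known to come from an abelian scheme if its Frobenius traces lie in a number field. We remove the hypothesis on traces for every curve over a totally real or CM field, provided that $\ell \ne 2,5$ and the residual geometric monodromy is not projectively cyclic or dihedral. Over an arbitrary number field, and with no residual hypothesis, we weaken it: for instance, it is enough that the traces lie in $\bQ^{\rm ab}$, or have bounded degree.
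\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field, let $U$ be a dense open subset of a smooth proper geometrically connected curve $C/K$, and let $L$ be an irreducible lisse $\ol{\bQ}_\ell$-sheaf of rank two on $U$. We say that $L$ {\bf comes from an abelian scheme} if it is a direct summand of $\rR^1 f_* \ol{\bQ}_\ell$ for some abelian scheme $f \colon A \to U$. Consider the following conditions:
\begin{enumerate}
\item[(a)] The determinant of $L$ is $\ol{\bQ}_\ell(-1)$.
\item[(b)] For some $N$, the sheaf $L$ extends to a smooth model $\cU$ of $U$ over $\cO_K[1/N]$.
\item[(c)] The trace $a(x)$ of geometric Frobenius is rational for all closed points $x$ of $\cU$.
\item[(d)] The geometric local monodromy of $L$ is infinite at some point $c$ of $C_{\ol K}$.
\end{enumerate}
Snowden and Tsimerman \cite{ST} proved that (a)--(d) force $L$ to be the cohomology of a family of elliptic curves. (They write the twist in (a) with the opposite sign.) Krishnamoorthy, Yang and Zuo \cite[Theorem~1.4]{KYZ} proved that $L$ comes from an abelian scheme if (c) is weakened to ask that the $a(x)$ lie in one number field. They note that (b) is automatic, and that bounding the field of traces is what separates their theorem from the relative Fontaine--Mazur conjecture of \cite{LZ,Pe} for these sheaves \cite[Remark~1.5]{KYZ}.

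Our main result makes no assumption on the traces. Let $\ol L$ be the semisimplified reduction of $L$.

\begin{theorem} \label{thm:cm}
Let $K$ be totally real or CM. Assume that $L$ satisfies {\rm (a), (b), (d)} and
\begin{enumerate}
\item[\rm (e)] $\ell \ne 2,5$, and the image of $\pi_1(U_{\ol K})$ in $\PGL_2(\ol{\bF}_\ell)$ defined by $\ol L$ is neither cyclic nor dihedral.
\end{enumerate}
Then $L$ comes from an abelian scheme.
\end{theorem}

Here the Klein four-group counts as dihedral. Nothing is assumed about the genus of $C$, its rational or real points, or the behavior of $C$ and $L$ at the places above $\ell$. For general $K$ and $\ell$ we prove the following.

\begin{theorem} \label{thm:gal}
Let $K$ be any number field. Assume that $L$ satisfies {\rm (a), (b), (d)} and
\begin{enumerate}
\item[\rm (c$'$)] the $a(x)$ lie in a possibly infinite Galois extension $\cE$ of a number field $E_0$, and $\cE$ embeds in a finite extension of $\bQ_r$ for some prime $r$.
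\end{enumerate}
Then $L$ comes from an abelian scheme.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:gal} contains the theorem of \cite{KYZ}. It also applies if the $a(x)$ are algebraic of bounded degree, as $\bQ_r$ has finitely many extensions of each degree. Since $L$ is defined over a finite extension of $\bQ_\ell$, it applies whenever the $a(x)$ generate a Galois extension of some number field $E_0$. In particular, it applies if they all lie in $E_0^{\rm ab}$.
\end{remark}

\begin{remark}
In both theorems it follows that, after enlarging $N$, the $a(x)$ generate a number field. Indeed, by Faltings' theorem, $L$ is isomorphic to the image of an idempotent of $\End(A) \otimes \ol{\bQ}$. It also follows that the Fontaine--Mazur conjecture holds for the fiber of $L$ at every closed point of $U$. In Theorem~\ref{thm:cm} this includes points whose residue fields are neither totally real nor CM.
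\end{remark}

\begin{question}
Do (a), (b) and (d) alone suffice, for all $K$ and $\ell$? We do not prove this, and we do not address (d). The restriction on $K$ and condition (e) are used only in Proposition~\ref{prop:pencil}. Thorne \cite{Th} has proved potential modularity theorems over totally real fields with no residual hypothesis. To use such results here, one would need them in a family, over extensions of bounded degree.
\end{question}

Among earlier work, Shimizu \cite{Sh} applies potential automorphy to horizontal curves to construct compatible systems on arithmetic schemes, assuming that the traces lie in a number field. Krishnamoorthy and Lam \cite{KL} bound the trace fields of cohomologically rigid local systems.

\subsection{Summary of the proof}

For a place $v$ of $K$, let $E_v$ be the field generated by the traces at points of $\cU$ over $v$. By Drinfeld's work it is a number field. The problem is to bound it as $v$ varies.
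\begin{itemize}
\item It suffices to bound $[E_v:\bQ]$ for infinitely many $v$. For this we follow \cite{ST,KYZ} and lift Drinfeld's abelian schemes to characteristic zero. The height bound that is needed is in \cite{KYZ} when the residue characteristic splits in $E_v$, and in \cite{La} when it is unramified. We prove it in general.
\item For Theorem~\ref{thm:gal}, conjugates of $E_v$ give fixed points of Frobenius on an $r$-adic character space. We show that the number of these is bounded when Frobenius is close to one fixed Frobenius element. This was suggested by Litt's finiteness theorem \cite{Li} and by arguments in Wiesend's class field theory \cite{KS}.
\item For Theorem~\ref{thm:cm}, we show that the fibers of $L$ are ordinary at suitable $\ell$-adic points near $c$. We then run Taylor's potential automorphy argument \cite{Ta} in a family. This gives a pencil of closed points whose fibers are automorphic over CM fields of bounded degree.
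\item Suppose that $\sigma \in \Aut(\bC)$ fixes the traces in characteristics less than $p$, but not in characteristic $p$. The pencil supplies many pairs $(\Pi,\Pi^\sigma)$ of cusp forms, of conductor $p^{O(1)}$, which are distinct but agree at small primes. A large sieve inequality shows that this is impossible for large $p$. The induction on $p$ is modeled on Deligne's proof that trace fields over finite fields are number fields \cite{De3}. The use of the large sieve goes back to Linnik, and to Duke and Kowalski \cite{DK} for automorphic forms.
\end{itemize}

\subsection{Outline}

Section~\ref{s:bg} collects the results that we quote. The reduction to bounding $[E_v:\bQ]$ is in \S\ref{s:lift}, and Theorem~\ref{thm:gal} is proved in \S\ref{s:gal}. We find ordinary fibers in \S\ref{s:ord} and build the pencil in \S\ref{s:pencil}. Theorem~\ref{thm:cm} is proved in \S\ref{s:proof}.

\section{Background} \label{s:bg}

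From now on $L$ satisfies (a), (b) and (d). We fix a lattice $\cL$ in $L$ over the integers $\cO_M$ of a finite extension $M/\bQ_\ell$ with residue field $\bF$. For a point $y$ of $U$ with values in a field $F$, we write $\rho_y \colon G_F \to \GL_2(\cO_M)$ for the fiber. We put $\Gamma=\pi_1(U_{\ol K})$, which is topologically finitely generated, and write $\epsilon$ for the cyclotomic character.

\subsection{Monodromy}

\begin{lemma} \label{lem:cusp}
Suppose that $c$ is rational over a number field or $\ell$-adic field $F \supset K$, and let $D \subset \pi_1(U_F)$ be its decomposition group. The logarithm of monodromy $\nu$ at $c$ has a $D$-stable line as its image, and $D$ acts on this line by a character $\eta$ with $\eta^2=1$. Moreover, the image of $\Gamma$ is Zariski dense in $\SL_2$.
\end{lemma}

\begin{proof}
By Grothendieck's monodromy theorem and (d), $\nu \colon L(1) \to L$ is nilpotent, non-zero and $D$-equivariant. So $D$ acts on the quotient line by $\eta\epsilon^{-1}$, and (a) gives $\eta^2=1$. The image of $\Gamma$ contains a non-trivial unipotent element. A $\Gamma$-stable line would thus be unique, hence stable under $\pi_1(U)$, which is impossible. Finally, $\SL_2$ has no proper irreducible closed subgroup containing a non-trivial unipotent element.
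\end{proof}

In particular, our hypotheses survive pullback along a connected finite \'etale cover $U' \to U$, which may involve an extension of $K$. If the pullback comes from an abelian scheme $B$, then $L$ embeds in the cohomology of $\Res_{U'/U} B$. It is a summand by Faltings' semisimplicity theorem \cite[Chapter~VI]{FW}. We may therefore pass to such covers when proving that $L$ comes from an abelian scheme.

Put $S=\Spec \cO_K[1/N]$. We enlarge $N$ freely. We assume that $6\ell \cdot \#\GL_2(\bF)$ divides $N$, and that $\cU$ is the complement of an \'etale divisor in a smooth proper curve $\cC/S$. A closed point $v$ of $S$ has residue field $\kappa_v$ of order $q_v$. The specialization map from $\Gamma$ to the tame fundamental group of $\cU_{\ol v}$ is surjective, is compatible with inertia groups and Frobenius, and is an isomorphism on quotients of order prime to $q_v$ \cite[XIII]{SGA1}. Thus $L_v=L \vert_{\cU_v}$ is tame, has geometric monodromy group $\SL_2$, and has infinite local monodromy somewhere.

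\subsection{Drinfeld's abelian schemes}

Let $E_v$ be generated by the $a(x)$, and $E_v^{\ad}$ by the $a(x)^2$, as $x$ runs over the closed points of $\cU_v$.

\begin{proposition} \label{prop:drinfeld}
The field $E_v$ is a number field. There is an abelian scheme $f \colon A_v \to \cU_v$ of dimension $[E_v:\bQ]$, with an action of $\cO_{E_v}$ and with potentially totally toric reduction at some boundary point, such that for each prime $r \nmid q_v$
\[
\rR^1 f_* \ol{\bQ}_r = \bigoplus_{\tau \colon E_v \to \ol{\bQ}_r} L_v^\tau.
\]
Here $L_v^\tau$ has rank two, determinant $\ol{\bQ}_r(-1)$ and traces $\tau(a(x))$. It is tame, is pure of weight one, and has geometric monodromy group $\SL_2$. The inclusion $E_v \subset \ol{\bQ}_\ell$ gives $L_v$.
\end{proposition}

\begin{proof}
The abelian scheme is due to Drinfeld \cite{Dr1,Dr2}; see \cite[Theorem~2.2]{KYZ} for this form. The $L_v^\tau$ are a compatible system, so tameness passes from $L_v$ to all of them \cite[Th\'eor\`eme~9.8]{De1}. Each geometric monodromy group is reductive by purity \cite[3.4.1]{De2}, and contains a non-trivial unipotent element because of the toric reduction.
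\end{proof}

\begin{lemma} \label{lem:goursat}
Let $\tau,\tau' \colon E_v \to \ol{\bQ}_r$. If they agree on $E_v^{\ad}$, then $L_v^{\tau'} \cong L_v^\tau \otimes \chi$ with $\chi^2=1$. Otherwise, $L_v^\tau \oplus L_v^{\tau'}$ has geometric monodromy group $\SL_2 \times \SL_2$. In particular, $[E_v:E_v^{\ad}] \le 2 \cdot \#\Hom(\Gamma,\pm 1)$.
\end{lemma}

\begin{proof}
By Chebotarev's theorem, $\tau$ and $\tau'$ agree on $E_v^{\ad}$ if and only if the two rank three adjoint sheaves are isomorphic. In that case the projective representations are conjugate. So the sheaves differ by a twist $\chi$, and determinants give $\chi^2=1$. Counting such $\chi$ gives the last assertion.

If the joint group is not $\SL_2 \times \SL_2$, Goursat's lemma shows that the adjoint sheaves are geometrically isomorphic. They then differ by a character of $G_{\kappa_v}$. Its cube is trivial by determinants and its square is trivial by self-duality, so they are isomorphic.
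\end{proof}

\subsection{Automorphic representations} \label{ss:aut}

Let $F$ be an imaginary CM field, let $r$ be a prime, and fix $\iota \colon \ol{\bQ}_r \cong \bC$. Let $\rho \colon G_F \to \GL_2(\ol{\bQ}_r)$ be almost everywhere unramified, with determinant $\epsilon^{-1}$. We call $\rho$ {\bf ordinary} at $w \mid r$ if $G_{F_w}$ preserves a line on which inertia has finite image. Such a line is unique, so this can be checked on an open subgroup. We call $\rho$ {\bf automorphic} if it is attached to a cuspidal regular algebraic representation $\Pi$ of $\PGL_2(\bA_F)$ of weight zero. The eigenvalue of $T_w$ is then $\iota(\tr \rho({\rm Frob}_w))$ for almost all $w$. We call $\ol\rho$ {\bf decomposed generic} if there is a prime $r' \ne r$, completely split in $F$, such that at each place above $r'$ it is unramified and the ratio of the Frobenius eigenvalues is not $(r')^{\pm 1}$.

The following is a special case of a theorem of Allen, Khare and Thorne \cite[Theorem~8.1]{AKT}, which refines \cite[Theorem~6.1.2]{ACC} in rank two.

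\begin{theorem} \label{thm:akt}
Let $r \ne 2,5$. Suppose that $\rho$ is ordinary at all $w \mid r$, and that $\ol\rho$ is decomposed generic and absolutely irreducible on $G_{F(\zeta_r)}$. Suppose also that $\ol\rho$ is the reduction of an automorphic representation whose $\Pi$ is unramified at each $w \mid r$, with $T_w$-eigenvalue an $r$-adic unit under $\iota^{-1}$. Then $\rho$ is automorphic.
\end{theorem}

Let $\rho$ be attached to $\Pi$. By Varma \cite{Va}, they match under the local Langlands correspondence up to semisimplification at every $w \nmid r$. Since $\Pi_w$ is generic, this has two consequences. If $\rho$ is unramified at $w$, with Frobenius eigenvalues of equal absolute value, then $\Pi_w$ is unramified with the expected $T_w$-eigenvalue. If inertia at $w$ has infinite image, then $\Pi_w$ is a twist of the Steinberg representation.

By Clozel \cite[Th\'eor\`eme~3.13]{Cl}, for each $\sigma \in \Aut(\bC)$ there is a cuspidal $\Pi^\sigma$ of weight zero whose finite part is the $\sigma$-conjugate of that of $\Pi$.

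\begin{lemma} \label{lem:cond}
Suppose that $r=\ell$ and that $\rho$ takes values in $\GL_2(M)$. Then the conductor exponent of $\Pi^\sigma_w$ is bounded in terms of $M$ and $[F:\bQ]$, for all $\sigma$ and all finite $w$.
\end{lemma}

\begin{proof}
Conjugation preserves conductors, so it is enough to treat $\Pi$. If $\sigma$ fixes $\iota(M)$ pointwise, then $\Pi^\sigma \cong \Pi$ by strong multiplicity one. The local Langlands correspondence commutes with $\sigma$ up to an unramified twist \cite[\S 7]{He}. So in the Weil--Deligne parameter of $\Pi_w$, inertia acts through a finite subgroup of $\SL_2(\bC)$ with traces in $\iota(M)$. The quadratic extensions of $M$ contain only finitely many roots of unity, so this subgroup has bounded exponent, hence bounded order. Thus inertia is killed by an extension of $F_w$ of bounded degree. This extension is tame if the residue characteristic is large, and otherwise lies in a finite list.
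\end{proof}

\subsection{Points with local conditions}

We use the following form of Moret-Bailly's theorem \cite[Th\'eor\`eme~1.3]{MB}.

\begin{theorem} \label{thm:mb}
Let $W/\bQ$ be a smooth geometrically connected variety. For each $r$ in a finite set of places of $\bQ$, let $k_r/\bQ_r$ be a finite Galois extension, and let $\Omega_r \subset W(k_r)$ be non-empty, open and Galois stable. Then the closed points of $W$ all of whose $\ol{\bQ}_r$-points lie in $\Omega_r$, for every such $r$, are Zariski dense.
\end{theorem}

\section{Lifting to characteristic zero} \label{s:lift}

\begin{proposition} \label{prop:lift}
Suppose that $[E_v:\bQ] \le d$ for infinitely many $v$. Then $L$ comes from an abelian scheme.
\end{proposition}

We first bound heights. For a semistable abelian variety $A$ over the function field of a curve, $\omega_A$ denotes the bundle of invariant differentials of its N\'eron model.

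\begin{lemma} \label{lem:height}
Let $X$ be a smooth proper connected curve over $k=\ol{\bF}_p$ with function field $F$. Let $A/F$ be a semistable abelian variety of dimension $g$, with an action of the integers of a number field $E$ of degree $g$. Suppose that its points of bad reduction form a non-empty subset of a reduced divisor $D$. Then, after an isogeny of $p$-power degree,
\[
\deg \omega_A + \deg \omega_{A^\vee} \le g \deg \Omega^1_X(D).
\]
\end{lemma}

\begin{proof}
Let $x$ be a bad point. The character group $P$ of the toric part of the reduction is a non-zero free abelian group with an action of $\cO_E$, so it has rank $g$. Thus $A$ is uniformized over $F_x$ as $T/Q$, where $T=\Hom(P,\mathbf{G}_m)$ and $Q \subset T(F_x)$ is an invertible $\cO_E$-module. The inclusion of $Q$ is given by a period homomorphism
\[
q \colon I \to F_x^\times, \qquad I=Q \otimes_{\cO_E} P.
\]
The component group at $x$ is $\Hom(P,\bZ)/Q$. Choose $A$ within its class under $\cO_E$-linear $p$-power isogenies so that this group is as small as possible.

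The Kodaira--Spencer pairing $\omega_A \otimes \omega_{A^\vee} \to \Omega^1_X(D)$ is given over $F_x$ by $\dlog q$ \cite[III.9]{FC}. If it is generically non-degenerate, the inequality follows by taking determinants.

Suppose it is degenerate. Then the kernel of $\dlog q$ on $I \otimes_{\bZ} F_x$ contains a non-zero, and hence a simple, $\cO_E \otimes F_x$-submodule. The simple submodules are spanned by the $\cO_E$-eigenlines in the spaces $J_\fp \otimes_{\bF_p} k$, where $\fp \mid p$ and $J_\fp=p\fp^{-1}I/pI$. So $\dlog q$ kills one such eigenline. The Cartier operator fixes logarithmic forms and takes $p$th roots of constants. Hence the kernel of $\dlog q$ on $J_\fp \otimes k$ is stable under the Frobenius of $k$. This permutes the eigenlines transitively, so $\dlog q$ vanishes on $J_\fp$.

It follows that $q(p\fp^{-1}I)$ consists of $p$th powers. The rule $i \mapsto q(pi)^{1/p}$ then extends $q$ to $\fp^{-1}I$, so the lattice $Q$ extends to a lattice $\fp^{-1}Q \subset T(F_x)$. As $T[\fp]$ is infinitesimal, $\fp^{-1}Q/Q$ is the group of all geometric points of $A[\fp]$. These points are algebraic over $F$ and rational over the separable extension $F_x$. They therefore form an $\cO_E$-stable \'etale subgroup scheme of $A$ over $F$. The quotient is uniformized as $T/\fp^{-1}Q$ and has a smaller component group, a contradiction.
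\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $U' \to U_{\ol K}$ be the finite cover defined by the intersection of the kernels of all homomorphisms $\Gamma \to \GL_{2d}(\bF_3)$. Define it over a finite extension $K'$ of $K$, and spread it out to $\cU' \subset \cC'$ over an open subset $S'$ of $\Spec \cO_{K'}$.

Let $v$ be as in the hypothesis, of large residue characteristic $p$. By specialization, $A_v[3]$ is constant on $\cU'_{\ol v}$, so $A_v$ is semistable there. Modify it over $\cU'_{\ol v}$ as in Lemma~\ref{lem:height}. By Zarhin's trick, $B_v=(A_v \times A_v^\vee)^4$ has a principal polarization. It also has a full level three structure, and $\deg \omega_{B_v}$ is bounded independently of $v$. It thus defines a map from $\cC'_{\ol v}$ to the minimal compactification of $\cA_{8g,1,3}$, for some $g \le d$. This map has bounded degree with respect to the ample Hodge bundle \cite[V.2.5]{FC}, and carries $\cU'_{\ol v}$ into the interior.

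Maps with these two properties form a constructible subset of a finite type Hom scheme over $S'$. Stratifying it, we get a finite type $S'$-scheme $\cM$, and an abelian scheme over $\cU' \times_{S'} \cM$ having each $B_v$ among its fibers. After shrinking $S'$, we may assume that $\cM$ is flat over $S'$, and that no residue characteristic divides $\ell \cdot \#\GL_{16d}(\bF_\ell)$.

Take one $v$ that remains. By flatness, its point of $\cM$ is the specialization of a point over a number field $K''$. We obtain an abelian scheme $f \colon B \to U'_{K''}$ reducing to $B_v$. Both $L$ and $V=\rR^1 f_* \ol{\bQ}_\ell$ have monodromy of order prime to $p$. So specialization shows that
\[
W=\Hom_{\pi_1(U'_{\ol K})}(L,V)
\]
is non-zero. This is a representation of $G_{K''}$, and $L \otimes W$ embeds in $V$.

Enlarge $K''$ so that some point above $c$ is rational. At this point $B$ is semistable, and the decomposition group acts on the image of $\nu$ in $V$ through a finite quotient \cite[IX]{SGA7}. This image contains $\eta \otimes W$, with $\eta$ as in Lemma~\ref{lem:cusp}. So $G_{K''}$ has finite image on $W$. After a further extension $L$ embeds in $V$, and we conclude by Weil restriction.
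\end{proof}

\section{Proof of Theorem~\ref{thm:gal}} \label{s:gal}

Let $M'/\bQ_r$ be a finite extension, with integers $\cO'$, uniformizer $\varpi$ and residue field $\bF'$. The outer action of $G_K$ on $\Gamma$ permutes the characters of continuous representations $\Gamma \to \SL_2(\ol{\bQ}_r)$.

\begin{proposition} \label{prop:fixed}
There are an integer $\mu$ and a non-empty open subset of $G_K$, each element of which fixes at most $\mu$ such characters with values in $\cO'$.
\end{proposition}

\begin{proof}
There are finitely many continuous two-dimensional determinants of $\Gamma$ over $\bF'$, in the sense of Chenevier, with trivial determinant character. Let $R$ be the product of their universal deformation rings over $\cO'$, again with trivial determinant character. It is a complete noetherian semilocal ring \cite[\S 3]{Ch}, say with radical $\fm$. The universal determinant modulo $\fm^i$ factors through a finite characteristic quotient of $\Gamma$. So an open subgroup of $G_K$ acts trivially on $R/\fm^i$.

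Let $R'$ be the $\varpi$-adic completion of the subring $R[\fm/\varpi]$ of $R[1/\varpi]$. It is topologically of finite type over $\cO'$, and every $\cO'$-point of $R$ extends to it. An element of $G_K$ that is trivial on $R/\fm^{i+1}$ is trivial on $R'/\varpi^i$. For $g \in G_K$, let $R'_g$ be the quotient of $R'$ by the ideal generated by the elements $gf-f$.

Choose a closed point $v_0$ of $S$ whose residue characteristic does not divide $r \cdot \#\SL_2(\bF')$, and let $g$ be a Frobenius element at $v_0$. A $\ol{\bQ}_r$-point of $R'_g$ gives a semisimple representation of $\Gamma$ whose image has order prime to $q_{v_0}$. It thus gives a tame local system on $\cU_{\ol v_0}$ that is fixed by Frobenius. There are finitely many of these, by the Langlands correspondence in the irreducible case \cite[Theorem~1.1]{EK} and by class field theory otherwise. So the affinoid algebra $R'_g[1/\varpi]$ has finite dimension $\mu$ over $M'$.

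Choose $i$ such that $\varpi^i$ kills the $\varpi$-power torsion of $R'_g$. Then $\varpi^i R'_g$ is free of rank $\mu$ over $\cO'$. For all $g'$ in a neighborhood of $g$, we have $R'_{g'}/\varpi^{i+1}=R'_g/\varpi^{i+1}$. By completeness, $\varpi^i R'_{g'}$ is then generated over $\cO'$ by $\mu$ elements. Hence $R'_{g'}$ has at most $\mu$ points over $\cO'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gal}]
Choose an embedding $j \colon \cE \to M'$ with $M'/\bQ_r$ finite. By Chebotarev's theorem, infinitely many $v \nmid r$ have a Frobenius element in the open set of Proposition~\ref{prop:fixed}. Fix such a $v$.

The maps $j \circ \gamma$, for $\gamma \in \Gal(\cE/E_0)$, restrict to $[E_vE_0:E_0]$ distinct embeddings $\tau \colon E_v \to M'$. Each $L_v^\tau$ is tame, so it pulls back to a representation of $\Gamma$. Its character takes values in $\cO'$ and is fixed by the Frobenius element. Two sheaves $L_v^\tau$ with the same geometric restriction differ by a character of $G_{\kappa_v}$ of order at most two. So each character of $\Gamma$ arises from at most two $\tau$. Therefore $[E_v:\bQ] \le 2\mu [E_0:\bQ]$, and Proposition~\ref{prop:lift} applies.
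\end{proof}

\section{Ordinary fibers} \label{s:ord}

Let $k/\bQ_\ell$ be a finite extension, with an embedding $K \to k$ for which $c$ is $k$-rational. Choose a local parameter $s$ at $c$. The field $\bigcup_e k(\!(s^{1/e})\!)$ has absolute Galois group $G_k$, so the fiber of $\cL$ over it is a representation $\rho_c$ of $G_k$. By Lemma~\ref{lem:cusp}, it has a subrepresentation $\eta$ with quotient $\eta\epsilon^{-1}$, where $\eta^2=1$.

\begin{proposition} \label{prop:ord}
There is a non-empty open subset of $U(k)$ on which $\rho_y$ is ordinary and isomorphic to $\rho_c$ modulo $\ell$.
\end{proposition}

\begin{proof}
Let $O_m$ be the set of $y \in U(k)$ with $\rho_y/\ell^m \cong \rho_c/\ell^m$. It is the image of the $k$-points of a finite \'etale cover of $U_k$, namely the scheme of isomorphisms from $\rho_c/\ell^m$ to $\cL/\ell^m$. So it is open. This cover has a point over $\bigcup_e k(\!(s^{1/e})\!)$. Its smooth compactification thus has a $k$-point, and hence infinitely many. So $O_m$ is non-empty. We show that it consists of ordinary points when $m$ is large.

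As $L$ is geometrically irreducible, Petrov's theorem \cite[Theorem~1]{Pe} gives a character $\chi$ of $G_k$ such that $L \otimes \chi$ is de Rham on $U_k$. By \cite{LZ}, the Hodge--Tate weights of $\rho_y \otimes \chi$ do not depend on $y$.

The two-dimensional de Rham representations of $G_k$ over a fixed finite extension of $\bQ_\ell$ all become semistable over one finite extension of $k$. Indeed, inertia acts on $D_{\rm pst}$ through a finite group with traces in the coefficient field. As in Lemma~\ref{lem:cond}, this group has bounded order, and $k$ has finitely many extensions of bounded degree.

Being semistable over a given extension, with given Hodge--Tate weights, is a closed condition in a deformation space \cite[\S\S 2.5--2.7]{Ki2}. Since $\rho_c \otimes \chi$ is a limit of representations $\rho_y \otimes \chi$, it is de Rham with the same weights. Hence $\chi$ is de Rham. It follows that there is a finite extension $k'/k$ over which $\eta$ is trivial and every $\rho_y$, for $y \in U(k)$, is semistable with weights $\{0,1\}$ at each embedding.

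Let $y \in O_m$. If $\rho_y \vert_{G_{k'}}$ is not crystalline, the kernel of the monodromy operator on $D_{\rm st}$ has slope zero. It is then weakly admissible, and gives an unramified line. So $\rho_y$ is ordinary.

Otherwise $\rho_y^\vee \vert_{G_{k'}}$ is the Tate module of an $\ell$-divisible group $G$ over $\cO_{k'}$ \cite{Ki1}. Since $\rho_c^\vee$ has a trivial quotient over $k'$, there is a surjection $u \colon G[\ell^m]_{k'} \to \bZ/\ell^m$. By a theorem of Bondarko and of Vasiu and Zink \cite{VZ}, there is an integer $e$, depending only on $k'$, such that $\ell^e$ times any homomorphism between the generic fibers of finite flat commutative $\ell$-primary group schemes extends over $\cO_{k'}$. If $m>e$ then $\ell^e u \ne 0$, so $G$ is not connected. Its \'etale quotient gives an unramified $M$-linear quotient of $\rho_y^\vee[1/\ell]$ over $k'$. This has rank one by (a), so $\rho_y$ is again ordinary.
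\end{proof}

\section{A pencil of automorphic fibers} \label{s:pencil}

Fix $\iota \colon \ol{\bQ}_\ell \cong \bC$.

\begin{proposition} \label{prop:pencil}
Assume that $K$ is imaginary CM, that $U(K) \ne \emptyset$, and that {\rm (e)} holds. Then there are a smooth geometrically connected curve $Y/K$, a non-constant map $Y \to U$, a non-zero $h \in \bZ[t]$, a finite \'etale map $\phi \colon Y \to \Spec K[t,1/h]$, and a set $\cP$ consisting of all large integers in an arithmetic progression, with the following properties.
\begin{enumerate}
\item[\rm (i)] Every quadratic character of $\Gamma$ is trivial on $\pi_1(Y_{\ol K})$.
\item[\rm (ii)] The poles of $\phi$ on the smooth compactification of $Y$ map into $U$.
\item[\rm (iii)] For $t \in \cP$, the fiber $\phi^{-1}(t)$ is the spectrum of a field $F_t$.
\item[\rm (iv)] Let $\rho_t$ be the fiber of $\cL$ at $\phi^{-1}(t)$. For $t,t' \in \cP$, each field factor $F$ of $F_t \otimes_K F_{t'}$ is CM, and $\rho_t \vert_{G_F}$ is automorphic.
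\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a moduli space.} A rational point splits $\pi_1(U) \to G_K$. So the closed subgroup of $\Gamma$ generated by squares defines a geometrically connected cover of $U$ over $K$. By (e) and Dickson's classification, $\ol L$ is still geometrically irreducible on this cover. We replace $U$ with it. Then (i) will be automatic, and we use only the geometric irreducibility of $\ol L$.

Let $\sE/\bQ$ be an elliptic curve with good ordinary reduction at $\ell$, such that the image of $G_K$ on $\sE[5]$ contains $\SL_2(\bF_5)$. It exists by Hilbert irreducibility, and it does not have complex multiplication. Let $\widetilde K$ be the Galois closure of $K$ over $\bQ$. By Serre's open image theorem there is a prime $\ell' \ge 7$, different from $\ell$, of good ordinary reduction for $\sE$, such that the image of $G_{\widetilde K}$ on $\sE[\ell']$ contains $\SL_2(\bF_{\ell'})$. Choose a totally real field $H$, unramified at $\ell$ and $\ell'$, with a prime $\fl \mid \ell$ of residue field $\bF$ and a prime $\fl' \mid \ell'$ of degree one.

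Let $Z \to U$ classify Hilbert--Blumenthal abelian varieties $A$ for $\cO_H$, with the polarization type of $\sE \otimes \cO_H$, together with symplectic isomorphisms
\[
A[\fl] \cong \ol L^\vee, \qquad A[\fl'] \cong \sE[\ell'].
\]
As in \cite[\S 1]{Ta}, the geometric fibers are connected Hilbert modular varieties. So $Z$ is smooth, quasi-projective and geometrically connected, and $\ol L$ is geometrically irreducible on it. Put $W=\Res_{K/\bQ} Z$.

\emph{Step 2: local conditions.} We choose data as in Theorem~\ref{thm:mb}. At infinity we take $k_\infty=\bR$ and $\Omega_\infty=W(\bR)$, which is non-empty since $K$ is totally imaginary.

For $r \in \{\ell,\ell'\}$, take $k_r$ large, so that $W(k_r)$ is a product of sets $Z(k_r)$ indexed by the embeddings $K \to k_r$. Let $\Omega_r$ be the interior of the set where, in each coordinate, $A$ has good ordinary reduction and, if $r=\ell$, the fiber of $L$ is ordinary. This is non-empty for large $k_r$. Indeed, good ordinary reduction is an open condition. Also, $\sE \otimes \cO_H$ gives a point of $Z$ above any $y \in U(k_r)$ once $\ol\rho_y$ and $\sE[\ell\ell']$ are trivial. For $r=\ell$, we first make $\rho_c/\ell$ trivial and then take $y$ in the open set of Proposition~\ref{prop:ord}.

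We also use a finite set $\Sigma$ of distinct large primes, with $k_r=\bQ_r$. Here $W(\bQ_r)=\prod_{u \mid r} Z(K_u)$, and each factor is non-empty by the Lang--Weil bound. The conditions below fix residue discs in some of the factors.
\begin{itemize}
\item Let $G$ be the image of $\pi_1(Z)$ on $\ol L \oplus \sE[5] \oplus \sE[\ell']$. For each conjugacy class of $G$, Chebotarev's theorem gives a place $u$, over a large prime, and a residue disc in $Z(K_u)$ on which Frobenius lies in that class. We put the prime in $\Sigma$ and impose this disc.
\item The geometric monodromy group of $\ol L$ is irreducible, so it contains an element with distinct eigenvalues. Take a large $r$ that splits completely in the field of constants of the Galois cover of $Z$ trivializing $\ol L$. Then $r \equiv 1 \pmod \ell$. By Lang--Weil, for each $u \mid r$ there is a residue disc on which Frobenius is conjugate to this element. We put $r$ in $\Sigma$ and impose these discs.
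\item We put in $\Sigma$ a large prime that splits completely in $\widetilde K(\zeta_{\ell'})$ and whose Frobenius has distinct eigenvalues on $\sE[\ell']$.
\end{itemize}
Call a closed point of $W$ \emph{good} if it satisfies all these conditions, in the sense of Theorem~\ref{thm:mb}.

\emph{Step 3: automorphy.} A good point has a totally real residue field $F_1$, in which the primes of $\Sigma$ split completely. Let $F$ be a compositum of $K$, $F_1$ and any further totally real field in which these primes split completely. Then $F$ is CM, and we obtain $z \in Z(F)$, with abelian variety $A$ and image $y \in U(F)$. We claim that $\rho_y$ is automorphic.

The image of $G_F$ in $G$ meets every conjugacy class, so it is all of $G$. Thus $\ol\rho_y$, $\sE[5]$ and $\sE[\ell']$ are absolutely irreducible over $F(\zeta_\ell)$, $F(\zeta_5)$ and $F(\zeta_{\ell'})$ respectively. The last two items of Step~2 make $\ol\rho_y$ and $\sE[\ell']^\vee$ decomposed generic.

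An elliptic curve over a totally real field $F^+$ is modular if its $5$-torsion is absolutely irreducible over $F^+(\zeta_5)$ \cite[Theorem~3]{FLS}. So $\sE$ is modular over the maximal totally real subfield of $F$, and hence over $F$ by quadratic base change. Theorem~\ref{thm:akt} at $\ell'$ now shows that the $\fl'$-adic cohomology of $A$ is attached to some $\Pi_0$. Choose an embedding $H_\fl \to \ol{\bQ}_\ell$ compatible with our identification of residue fields. We may choose $\ol{\bQ}_{\ell'} \cong \bC$ to induce the same embedding of $H$ in $\bC$ as $\iota$ does. Then the $\fl$-adic cohomology of $A$, which lifts $\ol\rho_y$, is also attached to $\Pi_0$.

At a place $w \mid \ell$, the variety $A$ has potentially good ordinary reduction. So inertia acts on $T_{\fl'}A$ through a finite group. It acts trivially on $A[\fl']=\sE[\ell']$, so this finite group is trivial, and $A$ has good ordinary reduction at $w$. By \S\ref{ss:aut}, applied at $\ell'$, the representation $\Pi_{0,w}$ is unramified and its $T_w$-eigenvalue is an $\ell$-adic unit. Finally, $\rho_y$ is ordinary at $w$ by the choice of $\Omega_\ell$. Theorem~\ref{thm:akt} at $\ell$ proves the claim.

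\emph{Step 4: the pencil.} Good points are Zariski dense. Choose two whose images under $W_K \to Z \to U$ are disjoint. By Bertini's theorem there is a smooth geometrically connected curve $Y_0 \subset W$ over $\bQ$ through both. The map $Y_{0,K} \to U$ is non-constant.

As $Y_0$ meets each $\Omega_r$, Theorem~\ref{thm:mb} applies to $Y_0$. It gives a reduced divisor $\Delta$ of good points, of degree greater than twice the genus. Let $\phi$ be a function on the smooth compactification of $Y_0$ with polar divisor $\Delta$. Then $\phi$ is \'etale over $\infty$. By the implicit function theorem, $\phi^{-1}(t)$ consists of good points whenever $t \in \bQ$ is large at all of our finitely many places. Replace $\phi$ by $m_0\phi$, where $m_0$ is a product of high powers of the finite places involved. The fibers over all large integers $t \equiv 1 \pmod{m_0}$ then consist of good points.

Choose $h$ so that $\phi$ is \'etale away from its zeros, with fibers in $Y_0$, and let $Y$ be the preimage of $\Spec K[t,1/h]$ in $Y_{0,K}$. Property (ii) holds since $\Delta \subset Y_0$. By the Chebotarev form of Hilbert's irreducibility theorem \cite{Ek}, finitely many further congruence conditions on $t$, at large primes, ensure (iii). Each factor of $F_t \otimes_K F_{t'}$ is a field of the kind considered in Step~3, which gives (iv).
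\end{proof}

\section{Proof of Theorem~\ref{thm:cm}} \label{s:proof}

We may assume that $K$ is imaginary CM. By Theorem~\ref{thm:mb}, $\Res_{K/\bQ}U$ has a totally real point. So after a further CM extension we may assume that $U(K) \ne \emptyset$.

Take $Y,\phi,h,\cP$ as in Proposition~\ref{prop:pencil}, and put $n=\deg \phi$. Enlarge $N$ so that it is divisible by the modulus $m_1$ of $\cP$. Also arrange that $Y$ extends to a finite \'etale cover $\cY$ of $\Spec \cO_K[1/N][t,1/h]$, mapping to $\cU$ non-constantly on each fiber, and that $\cY$ is the complement of an \'etale divisor in a smooth proper curve over $S$. We regard the traces as complex numbers via $\iota$, and write $a(y)$ for the trace at a closed point $y$ of $\cY$. They are totally real, by purity and (a).

Say that $\sigma \in \Aut(\bC)$ {\bf fixes} $v$ if it is the identity on $E_v^{\ad}$. The theorem will follow from the next proposition.

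\begin{proposition} \label{prop:key}
There is a constant $p_0$ such that any $\sigma$ fixing all degree one points $v$ of $S$ with $q_v \le p_0$ fixes all degree one points of $S$.
\end{proposition}

Suppose that $\sigma$ does not fix a degree one point $v_1$, chosen with $p=q_{v_1}$ minimal. We must bound $p$ independently of $\sigma$. Below we assume that $p$ is large, and no implied constant depends on $\sigma$ or $p$. Let $\cQ$ be the set of degree one points $v$ with $p/2<q_v<p$. These are fixed by $\sigma$, and $\#\cQ \asymp p/\log p$.

For $t \in \cP$ and a closed point $v \nmid h(t)$ of $S$, put
\[
\lambda_t(v)=\frac{1}{q_v}\sum_{y \in \cY(\kappa_v),\ \phi(y)=t} a(y)\,\sigma(a(y)).
\]
This is real, and $|\lambda_t(v)| \le 4n$. Put $\lambda_t(v)=0$ at the other primes of $\cO_K$. Extend $\lambda_t$ multiplicatively to squarefree ideals, and by zero to the remaining ideals.

Let $v \in \cQ$. By Lemma~\ref{lem:goursat}, the conjugate of $L_v$ by $\sigma$ is a quadratic twist of $L_v$. By property (i) and specialization, the twisting character is geometrically trivial on $\cY_v$. So there is a sign $\delta(v)$ with $\sigma(a(y))=\delta(v)a(y)$ for all $y \in \cY(\kappa_v)$. In particular,
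\begin{equation} \label{eq:pos}
\delta(v)\lambda_t(v) \ge 0 \qquad \text{for all } v \in \cQ \text{ and } t \in \cP.
\end{equation}

We use two consequences of Deligne's equidistribution theorem \cite[3.5]{De2}. They are uniform in $v$ and $\sigma$, because the sheaves are tame and the genus and number of punctures of $\cY_v$ are fixed. First,
\begin{equation} \label{eq:mean}
\frac{1}{q_v^2}\sum_{y \in \cY(\kappa_v)} a(y)^2 = 1+O(q_v^{-1/2}).
\end{equation}
Second, for $y \in \cY(\kappa_{v_1})$, write $a(y)=2\sqrt p \cos\theta(y)$ and $\sigma(a(y))=2\sqrt p \cos \theta'(y)$. By Lemma~\ref{lem:goursat}, the pairs $(\theta,\theta')$ become equidistributed for the product of two Sato--Tate measures as $p \to \infty$. We may therefore fix $y_0 \in \cY(\kappa_{v_1})$ such that
\begin{equation} \label{eq:generic}
f \cdot (\theta(y_0) \pm \theta'(y_0)) \notin \pi\bZ \qquad \text{for } 1 \le f \le n.
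\end{equation}

\begin{lemma} \label{lem:choose}
Put $m=\lfloor p^{1/2} \rfloor$. There are $t_1,\ldots,t_m \in \cP$, each at most $p^5$, and primes $r_1,\ldots,r_m \nmid N$ such that for each $j$:
\begin{enumerate}
\item $t_j \equiv \phi(y_0) \pmod p$;
\item inertia has infinite image under $\rho_{t_j}$ at some place above $r_j$;
\item $r_j \nmid h(t_i)$ for $i<j$;
\item $\sum_{v \in \cQ} \delta(v)\lambda_{t_j}(v) \ge \#\cQ/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c'$ be a point above $c$ on the compactification of $Y$, with residue field $K_1$. By (ii), $\phi(c')$ is finite, so it is a root of $h$. Suppose that the $t_i$ have been chosen for $i<j$. Only $O(m \log p)$ primes divide $N\prod_{i<j} h(t_i)$. So we can find a prime $r_j<p/2$, not among them, that splits completely in $K_1$. This gives (3).

Pick a place $u \mid r_j$ of $K_1$, and consider $t \in \cP$ with $t \equiv \phi(c') \pmod u$. The extension of $\phi$ to the compactification of $\cY$ is finite flat. So at some place $w$ of $F_t$, the point $\phi^{-1}(t)$ has the same reduction as $c'$ has at $u$. The monodromy of $L$ has order prime to $r_j$. By Abhyankar's lemma, the image of inertia at $w$ therefore has finite index in the local monodromy group at $c'$. This gives (2).

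Together with (1), our conditions define an arithmetic progression of modulus $m_1pr_j$, which is prime to $q_v$ for all $v \in \cQ$. It has $\gg p^3$ terms in $[p^4,p^5]$. By \eqref{eq:mean}, the average of $\delta(v)\lambda_t(v)$ over these terms is $1+O(p^{-1/2})$ for each $v \in \cQ$. So one of the terms satisfies (4).
\end{proof}

\begin{lemma} \label{lem:orth}
There is an integer $b \ge 1$, independent of $\sigma$ and $p$, such that for $X \ge 2$
\[
\sum_{\fn} \lambda_{t_i}(\fn)\lambda_{t_j}(\fn)\, e^{-\rN\fn/X} \ll
\begin{cases} X(\log X)^b & \text{if } i=j, \\ p^b X^{3/4} & \text{if } i \ne j. \end{cases}
\]
\end{lemma}

\begin{proof}
Let $D(s)=\sum_\fn \lambda_{t_i}(\fn)\lambda_{t_j}(\fn)\rN\fn^{-s}$. Its coefficients are dominated by those of $\zeta_K(s)^{16n^2}$. Evaluating this at $s=1+1/\log X$ gives the case $i=j$.

Now let $i<j$, and let $F$ be a field factor of $F_{t_i} \otimes_K F_{t_j}$. By (iv), the restrictions of $\rho_{t_i}$ and $\rho_{t_j}$ to $G_F$ are attached to cuspidal representations $\Pi_i$ and $\Pi_j$. By \S\ref{ss:aut}, $\Pi_i$ and $\Pi_i^\sigma$ are unramified away from $Nh(t_i)$, with the expected Satake parameters, and similarly for $j$. These parameters are unitary by Proposition~\ref{prop:drinfeld}.

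By Ramakrishnan \cite[Theorem~M]{Ra}, the products $\Xi_i=\Pi_i \boxtimes \Pi_i^\sigma$ and $\Xi_j=\Pi_j \boxtimes \Pi_j^\sigma$ are automorphic on $\GL_4(\bA_F)$, with the expected local $L$- and $\varepsilon$-factors. Such a product is cuspidal if its two factors are not dihedral and are not twists of each other. Our factors are not dihedral, since by (2) each is a twist of Steinberg at some place. By (1), the point $y_0$ gives a degree one place of $F_{t_i}$, and a place of $F$ above it has residue degree $f \le n$. If $\Pi_i^\sigma$ were a twist of $\Pi_i$, then the ratios of Satake parameters at this place would agree up to inversion. This contradicts \eqref{eq:generic}. So $\Xi_i$ is cuspidal, and likewise $\Xi_j$.

Both are self-dual with trivial central character. They are not isomorphic: at some place above $r_j$, the representation $\Xi_i$ is unramified by (3), while the $L$-factor of $\Xi_j$ has degree at most two by (2). By Rankin--Selberg theory \cite{Co}, the function
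\[
\Lambda(s)=\prod_F L(s,\Xi_i \times \Xi_j)
\]
is therefore entire, and its completion is bounded in vertical strips and satisfies the usual functional equation. Here $F$ runs over the field factors of $F_{t_i} \otimes_K F_{t_j}$, and $L(s,\cdot)$ denotes the product over finite places.

Each $F$ has bounded degree, and is unramified over $K$ away from $Nh(t_i)h(t_j)$, an integer of size $p^{O(1)}$. So its discriminant is $p^{O(1)}$. By Lemma~\ref{lem:cond} and \cite{BH}, the conductor of $\Lambda$ is $p^{O(1)}$. The gamma factors lie in a finite set, as the forms have weight zero. The inverse roots of the local factor at a place $w$ have absolute value at most $\rN w$, so $\Lambda$ is uniformly bounded on the line $\operatorname{Re} s=3$. The functional equation and the Phragm\'en--Lindel\"of principle give
\[
\Lambda(s) \ll \big(p(2+|\operatorname{Im} s|)\big)^{O(1)} \qquad \text{for } 3/4 \le \operatorname{Re} s \le 3.
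\]

For $v \nmid Nh(t_i)h(t_j)$, the factor of $\Lambda$ at $v$ is $\det(1-q_v^{-s}g_v)^{-1}$, where $g_v$ is a unitary matrix of size $16n^2$. The places of the fields $F$ of degree one over $v$ correspond to pairs of points of $\cY(\kappa_v)$ above $t_i$ and $t_j$. Hence $\tr g_v=\lambda_{t_i}(v)\lambda_{t_j}(v)$, and the factor of $D/\Lambda$ at $v$ is $1+O(q_v^{-2\operatorname{Re}s})$. At each remaining $v$, the factor of $D$ is $1$, and that of $1/\Lambda$ is a polynomial in $q_v^{-s}$ of size $q_v^{O(1)}$.

So $D$ is holomorphic for $\operatorname{Re} s \ge 3/4$, and obeys a bound of the same form as $\Lambda$. The sum in the lemma is the inverse Mellin transform of $D$ times Euler's gamma function. Moving the contour to $\operatorname{Re} s=3/4$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $k=4b+4$ and $X=p^k$. Let $\cN$ be the set of products of $k$ distinct members of $\cQ$, and extend $\delta$ multiplicatively to $\cN$. Then $\#\cN \le X$, and each member of $\cN$ has norm at most $X$.

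By \eqref{eq:pos} and (4), the numbers $\delta(v)\lambda_{t_j}(v)$, for $v \in \cQ$, lie in $[0,4n]$ and have sum at least $\#\cQ/2$. Their $k$th elementary symmetric function therefore satisfies
\[
\sum_{\fn \in \cN} \delta(\fn)\lambda_{t_j}(\fn) \ge \frac{(\#\cQ/2-4nk)^k}{k!} \gg \frac{X}{(\log p)^k}.
\]
Sum over $j$, and apply the Cauchy--Schwarz inequality and then Lemma~\ref{lem:orth}. We find
\[
\frac{m^2X^2}{(\log p)^{2k}} \ll X \sum_{\fn} \Big( \sum_{j=1}^m \lambda_{t_j}(\fn) \Big)^2 e^{-\rN\fn/X} \ll mX^2(\log p)^b+m^2p^bX^{7/4}.
\]
Dividing by $m^2X^2$ gives $(\log p)^{-2k} \ll p^{-1/2}(\log p)^b+p^{-1}$. This bounds $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
Let $E$ be the compositum of the fields $E_v^{\ad}$ for the degree one points $v$ with $q_v \le p_0$. It is a number field. By Proposition~\ref{prop:key}, every automorphism of $\bC$ over $E$ fixes every degree one point $v$, so $E_v^{\ad} \subset E$ for all such $v$. Lemma~\ref{lem:goursat} then bounds $[E_v:\bQ]$ for infinitely many $v$, and Proposition~\ref{prop:lift} shows that $L$ comes from an abelian scheme.
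\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[ACC+]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, Potential automorphy over CM fields, \emph{Ann.\ of Math.} {\bf 197} (2023).

\bibitem[AKT]{AKT} P.~Allen, C.~Khare, J.~Thorne, Modularity of $\mathrm{GL}_2(\bF_p)$-representations over CM fields, \emph{Camb.\ J.\ Math.} {\bf 11} (2023). arXiv:1910.12986.

\bibitem[BH]{BH} C.~Bushnell, G.~Henniart, An upper bound on conductors for pairs, \emph{J.\ Number Theory} {\bf 65} (1997).

\bibitem[Ch]{Ch} G.~Chenevier, The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings, in \emph{Automorphic forms and Galois representations}, vol.~1, Cambridge, 2014.

\bibitem[Cl]{Cl} L.~Clozel, Motifs et formes automorphes: applications du principe de fonctorialit\'e, in \emph{Automorphic forms, Shimura varieties, and $L$-functions}, vol.~I, Academic Press, 1990.

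\bibitem[Co]{Co} J.~Cogdell, Lectures on $L$-functions, converse theorems, and functoriality for $\mathrm{GL}_n$, in \emph{Lectures on automorphic $L$-functions}, Fields Inst.\ Monogr.\ 20, 2004.

\bibitem[De1]{De1} P.~Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in Lecture Notes in Math.\ 349, 1973.

\bibitem[De2]{De2} P.~Deligne, La conjecture de Weil II, \emph{Publ.\ Math.\ IH\'ES} {\bf 52} (1980).

\bibitem[De3]{De3} P.~Deligne, Finitude de l'extension de $\bQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie, \emph{Mosc.\ Math.\ J.} {\bf 12} (2012).

\bibitem[Dr1]{Dr1} V.~Drinfeld, Elliptic modules II, \emph{Math.\ USSR Sb.} {\bf 31} (1977).

\bibitem[Dr2]{Dr2} V.~Drinfeld, Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\mathrm{GL}(2)$, \emph{Amer.\ J.\ Math.} {\bf 105} (1983).

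\bibitem[DK]{DK} W.~Duke, E.~Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent.\ Math.} {\bf 139} (2000).

\bibitem[Ek]{Ek} T.~Ekedahl, An effective version of Hilbert's irreducibility theorem, in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990.

\bibitem[EK]{EK} H.~Esnault, M.~Kerz, A finiteness theorem for Galois representations of function fields over finite fields (after Deligne), \emph{Acta Math.\ Vietnam.} {\bf 37} (2012).

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FW]{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

\bibitem[FLS]{FLS} N.~Freitas, B.~Le Hung, S.~Siksek, Elliptic curves over real quadratic fields are modular, \emph{Invent.\ Math.} {\bf 201} (2015).

\bibitem[He]{He} G.~Henniart, Sur la conjecture de Langlands locale pour $\mathrm{GL}_n$, \emph{J.\ Th\'eor.\ Nombres Bordeaux} {\bf 13} (2001).

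\bibitem[KS]{KS} M.~Kerz, A.~Schmidt, Covering data and higher dimensional global class field theory, \emph{J.\ Number Theory} {\bf 129} (2009).

\bibitem[Ki1]{Ki1} M.~Kisin, Crystalline representations and $F$-crystals, in \emph{Algebraic geometry and number theory}, Birkh\"auser, 2006.

\bibitem[Ki2]{Ki2} M.~Kisin, Potentially semi-stable deformation rings, \emph{J.\ Amer.\ Math.\ Soc.} {\bf 21} (2008).

\bibitem[KL]{KL} R.~Krishnamoorthy, Y.~H.~J.~Lam, Frobenius trace fields of cohomologically rigid local systems, arXiv:2308.10642.

\bibitem[KYZ]{KYZ} R.~Krishnamoorthy, J.~Yang, K.~Zuo, Constructing abelian varieties from rank 2 Galois representations, \emph{Compos.\ Math.} {\bf 160} (2024). arXiv:2208.01999.

\bibitem[La]{La} Y.~H.~J.~Lam, Boundedness of trace fields of rank two local systems, arXiv:2210.13563.

\bibitem[Li]{Li} D.~Litt, Arithmetic representations of fundamental groups II: finiteness, \emph{Duke Math.\ J.} {\bf 170} (2021).

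\bibitem[LZ]{LZ} R.~Liu, X.~Zhu, Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems, \emph{Invent.\ Math.} {\bf 207} (2017).

\bibitem[MB]{MB} L.~Moret-Bailly, Groupes de Picard et probl\`emes de Skolem II, \emph{Ann.\ Sci.\ \'Ecole Norm.\ Sup.} {\bf 22} (1989).

\bibitem[Pe]{Pe} A.~Petrov, Geometrically irreducible $p$-adic local systems are de Rham up to a twist, \emph{Duke Math.\ J.} {\bf 172} (2023).

\bibitem[Ra]{Ra} D.~Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$, \emph{Ann.\ of Math.} {\bf 152} (2000).

\bibitem[SGA1]{SGA1} A.~Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math.\ 224, 1971.

\bibitem[SGA7]{SGA7} A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math.\ 288, 1972.

\bibitem[Sh]{Sh} K.~Shimizu, Existence of compatible systems of lisse sheaves on arithmetic schemes, arXiv:1509.05941.

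\bibitem[ST]{ST} A.~Snowden, J.~Tsimerman, Constructing elliptic curves from Galois representations, \emph{Compos.\ Math.} {\bf 154} (2018). arXiv:1708.02656.

\bibitem[Ta]{Ta} R.~Taylor, Remarks on a conjecture of Fontaine and Mazur, \emph{J.\ Inst.\ Math.\ Jussieu} {\bf 1} (2002).

\bibitem[Th]{Th} J.~Thorne, Towards the Fontaine--Mazur conjecture for $\mathrm{GL}_2$, arXiv:2608.07186.

\bibitem[Va]{Va} I.~Varma, Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell \ne p$, \emph{Forum Math.\ Sigma} {\bf 12} (2024).

\bibitem[VZ]{VZ} A.~Vasiu, T.~Zink, Boundedness results for finite flat group schemes over discrete valuation rings of mixed characteristic, \emph{J.\ Number Theory} {\bf 132} (2012).

\end{thebibliography}

\end{document}
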